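\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\title[Localization for fractional Schr\"odinger operators]{Anderson--Bernoulli localization for relativistic fractional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B44, 47B80, 35R11, 35B60}
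\keywords{Anderson localization, Bernoulli potential, relativistic Schr\"odinger operator, unique continuation, multiscale analysis}

\begin{document}
\begin{abstract}
We study the operator $(-\Delta+m^2)^\sigma-m^{2\sigma}$ on $\R^d$ with a random potential of alloy type.
The law of the couplings need not be regular and may be Bernoulli.
For all $d\geq1$, $m>0$ and $0<\sigma<1$, we prove exponential and strong dynamical localization at the bottom of the spectrum.
This extends the theorem of Bourgain and Kenig to nonlocal kinetic energies, including $\sqrt{-\Delta+m^2}$.
The averaged eigenfunction correlator decays faster than any power, and the density of states is log-H\"older continuous of every order.
The proof rests on a quantitative continuation estimate for the fractional Laplacian and on a multiscale analysis that applies Sperner's theorem on many nested shells.
\end{abstract}
\maketitle

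\section{Introduction}

Fractional powers of $-\Delta+m^2$ serve as kinetic energies in relativistic quantum mechanics and generate the relativistic stable processes \cite{CMS}.
In a disordered medium, the states of low energy are expected to be trapped whatever the law of the disorder.
The basic test is a binary alloy, in which each site is either occupied or empty.
The randomness is then discrete, and one cannot average over a coupling constant.

We consider the random operator
\begin{equation}\label{eq:model}
 H=T+\sum_{j\in\Z^d}\omega_j\varphi_j\quad\text{in }L^2(\R^d),\qquad
 T=(-\Delta+m^2)^\sigma-m^{2\sigma},
\end{equation}
where $d\geq1$, $m>0$, $0<\sigma<1$ and $\varphi_j=\varphi(\cdot-j)$.
The function $\varphi\geq0$ is bounded, has compact support, and is bounded below by a positive constant on a ball $\{|x|<\delta_0\}$.
The supports of the $\varphi_j$ need not cover $\R^d$.
The couplings $\omega_j$ are independent with a common law $\mu$, of which we assume only that
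\[
 \{0,1\}\subset\supp\mu\subset[0,1].
\]
The usual Weyl sequence argument gives $\spec H=[0,\infty)$ almost surely.

For $T=-\Delta$ and Bernoulli couplings, localization near the energy zero is the theorem of Bourgain and Kenig \cite{BK}.
Our goal is to decide whether it holds for the nonlocal operator \eqref{eq:model}.
To our knowledge, this has been open in every dimension, even for $\sigma=1/2$.
Let $\chi_a$ be the indicator function of the unit cube centered at $a\in\Z^d$.

\begin{theorem}\label{thm:main}
There exist $E_*>0$ and $\gamma>0$ such that the following hold with $I=[0,E_*)$.
\begin{enumerate}
\item[(i)] Almost surely, the spectrum of $H$ in $I$ is pure point, and every eigenfunction $\psi$ with eigenvalue in $I$ satisfies $\norm{\chi_a\psi}\leq C_\psi e^{-\gamma|a|/2}$ for all $a\in\Z^d$.
\item[(ii)] For every $q>0$ there is a constant $C_q$ such that
\begin{equation}\label{eq:dynamical}
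 \E\sup_g\norm{\chi_ag(H)\chi_b}\leq C_q(1+|a-b|)^{-q},\qquad a,b\in\Z^d,
\end{equation}
where the supremum is over Borel functions with $|g|\leq\one_I$.
\end{enumerate}
\end{theorem}

Taking $g(E)=e^{-itE}\one_I(E)$ shows that all moments of a wave packet with energies in $I$ stay bounded in time, in expectation.
The proof also controls the density of states measure
\[
 \mathcal N(\cdot)=\E\operatorname{tr}\bigl(\chi_0\one_{(\cdot)}(H)\chi_0\bigr).
\]

\begin{theorem}\label{thm:dos}
For every $q>0$ there is a constant $C_q$ such that
\[
 \mathcal N([E-\eps,E+\eps])\leq C_q|\log\eps|^{-q},\qquad E\in I,\quad 0<\eps<1/2.
\]
\end{theorem}

For local operators, Bernoulli localization was first proved on the one-dimensional lattice \cite{CKM}.
Germinet and Klein \cite{GK} extended the result of \cite{BK} to general laws and to dynamical localization; see also \cite{AGKW}.
Their probability estimates decay like $L^{-pd}$ with $p<3/8$, which limits the exponents in the analogues of Theorems~\ref{thm:main}(ii) and~\ref{thm:dos}.
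The lattices $\Z^2$ and $\Z^3$ were treated in \cite{DS,LZ}.
For long-range hopping on a lattice, localization is known for regular laws \cite{AM}, and for Bernoulli couplings when the single-site potential has an infinite tail \cite{LSZ}, following \cite{Bourgain}.
For nonlocal operators in the continuum, Lifshitz tails were established in \cite{KP}.

The main obstacle is unique continuation.
The argument of \cite{BK} needs a lower bound $\exp(-R^\beta)$ for an eigenfunction at distance $R$ from its bulk, with $\beta<(1+\sqrt3)/2$.
For the fractional Laplacian, qualitative continuation goes back to Riesz \cite{Riesz}; see \cite{GSU,Seo,Prasad} for later results and \cite{RS} for stability estimates.
The quantitative bound of R\"uland and Wang \cite{RW} requires $\sigma>1/4$ and has the exponent $4\sigma/(4\sigma-1)$.
This exponent equals $2$ for $\sigma=1/2$, and it is admissible only for $\sigma$ close to $1$.

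We take the idea of propagating smallness independently of the medium from the stability argument of Qiu, Xu and Zhao \cite{QXZ} for an inverse random source problem.
They absorb the medium into an effective source, so that only a free multiplier has to be inverted.
They remove the pole of this multiplier, and then combine coercivity with quantitative continuation from one ball on which $u$ and $(-\Delta)^\sigma u$ are both small.
We let a single lattice site play the role of that ball.
An eigenvalue is insensitive to $\omega_j$ only if the eigenfunction $\psi$, and hence $T\psi$, is small near $j$.

In \cite{QXZ} the smallness travels along a chain of balls in the Caffarelli--Silvestre extension \cite{CS}.
This costs an unspecified power in the exponent, which is too much here.
We work instead in Mellin variables.
Away from its first pole the free multiplier gives a coercive estimate.
Near that pole, smallness on the ball forces a long string of approximate zeros.
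The result is the lower bound $\exp(-CR\log^2R)$ for every $0<\sigma<1$.
The subtraction of Taylor polynomials from Riesz kernels is taken from \cite{JK,Seo}, and zeros of Mellin transforms were used for nonlocal continuation in \cite{FKU}.

The probabilistic part builds on the multiscale analysis of \cite{FS,DK}, the free sites and Sperner argument of \cite{Bourgain,BK,DS}, and the Bernoulli decomposition of \cite{AGKW}.
Since our lower bound is almost exponential, the Sperner argument can be repeated on any fixed number of nested shells.
A repeated movement of eigenvalues on growing scales also appears in \cite{Imbrie}.
The repetition gives probability estimates of every polynomial order, and this shortens the rest of the proof.

Section~\ref{sec:direct} contains the deterministic estimates for finite-volume operators.
Section~\ref{sec:loc} proves the continuation estimate, a Wegner estimate and the two theorems.
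The appendix contains a Mellin identity and a covering lemma.

\section{Direct problem}\label{sec:direct}

On $\Z^d$ we use the maximum norm, and we call $\Lambda_L(x)=\{a\in\Z^d:|a-x|\leq L\}$ an $L$-box.
Unless stated otherwise, constants depend only on $d,\sigma,m,\varphi,\mu$.

\subsection{Finite-volume operators}
For $D\subset\Z^d$ and $\omega\in[0,1]^{\Z^d}$, set
\[
 W_D=\sum_{j\in D}(1-\omega_j)\varphi_j,\qquad
 H_D=T+\sum_{j\in\Z^d}\varphi_j-W_D,\qquad R_D(E)=(H_D-E)^{-1}.
\]
Thus $H_D$ acts on all of $\R^d$, and its couplings outside $D$ are equal to one.
It depends only on $\omega|_D$, and $H_{\Z^d}=H$.
For $Q\subset D$ we have
\begin{equation}\label{eq:nested}
 H_Q=H_D+W_{D\setminus Q}.
\end{equation}
Moreover, $0\leq W_D\leq C$, and there is a constant $s_0$ such that $\chi_aW_D=0$ when $\dist(a,D)>s_0$.

\begin{lemma}\label{lem:basic}
There are constants $c_1,c_2\in(0,1]$ with the following properties.
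\begin{enumerate}
\item[(a)] Let $n\geq1$. Suppose that every point of $\Z^d$ is within distance $n$ of a site $j$ with $j\notin D$ or $\omega_j\geq1/2$. Then $H_D\geq c_1n^{-d-2}$. In particular, $H_\emptyset\geq2E_1$ with $E_1=c_1/2$.
\item[(b)] If $H_D\geq2\lambda$ and $0\leq E\leq\lambda\leq1$, $\lambda>0$, then $\norm{\chi_aR_D(E)\chi_b}\leq C\lambda^{-1}e^{-c_2\lambda|a-b|}$.
\item[(c)] The projection $P=\one_{[0,1]}(H_D)$ satisfies $\norm P_{L^2\to L^\infty}+\norm{\chi_aP}_{\rm HS}\leq C$.
\item[(d)] If $D$ is finite, then the spectrum of $H_D$ below $2E_1$ is discrete, and at most $C|D|$ eigenvalues lie in $[0,E_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The symbol $t(\xi)$ of $T$ satisfies $t(\xi)\geq c\min\{|\xi|^2,1\}$. Hence
\[
 \norm{u(\cdot+y)-u}^2\leq C(1+|y|^2)\langle u,Tu\rangle.
\]
Let $G$ be the union of the balls of radius $\delta_0$ around the sites in the hypothesis.
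Then $\R^d$ is covered by at most $Cn^d$ translates $G+y$ with $|y|\leq Cn$. For each of them,
\[
 \norm u_{L^2(G+y)}^2\leq2\norm u_{L^2(G)}^2+2\norm{u(\cdot+y)-u}^2\leq Cn^2\langle u,H_Du\rangle.
\]
Summing over $y$ proves (a).

(b) Let $e$ be a coordinate vector. For small $\zeta\in\C$ we have $|t(\xi+\zeta e)-t(\xi)|\leq C|\zeta|(1+t(\xi))$, while $\norm{(1+T)R_D(E)}\leq C/\lambda$.
By a Neumann series, $e^{-i\zeta e\cdot x}R_D(E)e^{i\zeta e\cdot x}$ extends holomorphically from real $\zeta$ to a neighborhood of $|\zeta|\leq c_2\lambda$, with norm at most $2/\lambda$.
Taking $\zeta=\pm ic_2\lambda$ and a suitable $e$ proves (b).

(c) The semigroup of $T$ preserves positivity and the potential is nonnegative, so $|e^{-H_D}f|\leq e^{-T}|f|$.
Since $e^{-t(\xi)}\in L^2$, the operator $e^{-H_D}$ is bounded from $L^2$ to $L^\infty$, and so is $P$.
This also gives the Hilbert--Schmidt bound on a unit cube.

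(d) The function $W_D$ is a relatively compact perturbation of $H_\emptyset$.
A normalized eigenfunction with eigenvalue at most $E_1$ satisfies $\langle\psi,W_D\psi\rangle\geq E_1$.
The count now follows from (c).
\end{proof}

\subsection{Good boxes and free sites}
Let $L_0$ be a large integer, which is fixed in Proposition~\ref{prop:msa}. Put
\begin{equation}\label{eq:scales}
\begin{gathered}
 L_{k+1}=\lfloor L_k^{3/2}\rfloor,\qquad \epsilon_k=\exp(-L_k^{3/4}/2),\qquad
 n_0=\lceil\log^2L_0\rceil,\qquad E_0=\tfrac12c_1n_0^{-d-2},\\
 \gamma_0=c_2E_0,\qquad\gamma_{k+1}=\gamma_k-20L_k^{-1/4},\qquad\gamma=\gamma_0/2.
\end{gathered}
\end{equation}
For large $L_0$ we have $2E_0\leq E_1$ and $\gamma\leq\gamma_k\leq1$ for all $k$.

An $L_k$-box $Q$ is \emph{$E$-good} if $E\notin\spec H_Q$ and
\begin{equation}\label{eq:good}
 \norm{\chi_aR_Q(E)\chi_b}\leq\exp\bigl(L_k^{3/4}-\gamma_k|a-b|\bigr)\qquad\text{for all }a,b\in\Z^d.
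\end{equation}
Otherwise it is \emph{$E$-bad}.
By Lemma~\ref{lem:basic}(b), the bound \eqref{eq:good} also holds for $Q=\emptyset$, for all $k$ and all $E\in[0,E_0]$.
A site $j$ is \emph{$(k,E)$-free} if $\Lambda_{L_k}(j)$ is $E$-good for every value of $\omega_j\in[0,1]$, the other couplings being fixed.

Fix $k$ and $E\in[0,E_0]$, and write $\ell=L_k$.
A point $a\in\Z^d$ is \emph{protected in $D$} if there is a set $Q\subset D$, either empty or an $E$-good $\ell$-box, with $\dist(a,D\setminus Q)\geq\ell/4$.
The next lemma is a maximum principle for the protected points.

\begin{lemma}\label{lem:max}
Let $U\subset\Z^d$ contain all points that are not protected in $D$.
Let $|E'-E|\leq e^{-2\ell^{3/4}}$, and let $u\in L^2(\R^d)$ solve $(H_D-E')u=f$ with $f=\chi_{b_0}f$. Then, for every $a\in\Z^d$,
\[
 \norm{\chi_au}\leq\max\Bigl\{\sup_{b\in U}e^{-\gamma_{k+1}|a-b|}\norm{\chi_bu},\
 2e^{\ell^{3/4}-\gamma_{k+1}|a-b_0|}\norm f\Bigr\}.
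\]
\end{lemma}

\begin{proof}
Let $b$ maximize $e^{-\gamma_{k+1}|a-b|}\norm{\chi_bu}$. This maximum is at least $\norm{\chi_au}$, so we are done if $b\in U$.
Otherwise, let $Q$ protect $b$. By \eqref{eq:nested},
\[
 u=R_Q(E)\bigl(f+(W_{D\setminus Q}+E'-E)u\bigr).
\]
The choice of $b$ gives $\norm{\chi_cu}\leq e^{\gamma_{k+1}|b-c|}\norm{\chi_bu}$ for all $c$. Hence \eqref{eq:good} yields
\[
 \norm{\chi_bu}\leq e^{\ell^{3/4}-\gamma_k|b-b_0|}\norm f
 +\norm{\chi_bu}\,e^{\ell^{3/4}}\sum_{c\in\Z^d}e^{-20\ell^{-1/4}|c|}
 \bigl(C\one_{\{|c|\geq\ell/5\}}+e^{-2\ell^{3/4}}\bigr).
\]
The last sum is at most $C\ell^{d/4}e^{-2\ell^{3/4}}$.
For large $L_0$ the second term is therefore at most $\frac12\norm{\chi_bu}$.
Absorbing it and multiplying by $e^{-\gamma_{k+1}|a-b|}$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:step}
Let $E\in[0,E_0]$, $\ell=L_k$ and $\Lambda=\Lambda_{L_{k+1}}(j)$.
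\begin{enumerate}
\item[(a)] Suppose that $\Lambda$ does not contain two disjoint $E$-bad $\ell$-boxes.
If $|E'-E|\leq\epsilon_{k+1}$ and $\dist(E',\spec H_\Lambda)\geq\epsilon_{k+1}$, then $\Lambda$ is $E'$-good.
\item[(b)] Suppose that $j$ is $(k,E)$-free and that all $\ell$-boxes in $\Lambda\setminus\{j\}$ are $E$-good. Then $j$ is $(k+1,E)$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:cover} with $S=\emptyset$, the set $U$ of unprotected points has diameter at most $6\ell$.
The quantity $\norm{\chi_aR_\Lambda(E')\chi_b}$ is symmetric in $a$ and $b$.
Applying Lemma~\ref{lem:max} once in each variable gives
\[
 \norm{\chi_aR_\Lambda(E')\chi_b}\leq\max\bigl\{e^{6\ell}\epsilon_{k+1}^{-1},\,2e^{\ell^{3/4}}\bigr\}e^{-\gamma_{k+1}|a-b|}.
\]
Since $6\ell\leq L_{k+1}^{3/4}/2$, this implies \eqref{eq:good} at the scale $L_{k+1}$.

(b) By Lemma~\ref{lem:cover} with $S=\{j\}$, every point is protected in $\Lambda$, whatever the value of $\omega_j$.
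Lemma~\ref{lem:max} with $U=\emptyset$ shows that $E$ is not an eigenvalue, so $E\notin\spec H_\Lambda$ by Lemma~\ref{lem:basic}(d).
The same lemma then gives \eqref{eq:good}.
\end{proof}

\section{Localization problem}\label{sec:loc}

We begin with the continuation estimate on which the Wegner estimate rests.
Let $B_R$ denote the Euclidean ball of radius $R$ centered at the origin.
For bounded functions $u$ and $f$, the equation $(-\Delta)^\sigma u=f$ means that $\int u\,(-\Delta)^\sigma\phi=\int f\phi$ for all Schwartz functions $\phi$ whose Fourier transform vanishes near zero.

\begin{lemma}\label{lem:uc}
Let $n\geq2$, $0<\sigma<1$ and $M\geq1$. Suppose that $(-\Delta)^\sigma u=Vu$ in $\R^n$, with $|u|\leq M$ and $|V|\leq M$.
If $R\geq2$ and $\norm u_{L^2(B_R)}\geq1/M$, then
\[
 \norm u_{L^2(B_1)}\geq\exp(-CR\log^2R),
\]
where $C$ depends only on $n,\sigma,M$.
\end{lemma}

\begin{proof}
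Put $\eps=\norm u_{L^2(B_1)}$. We may assume that $R$ is large and that $\eps\leq e^{-R}$.
In this proof the constants, and an exponent $\alpha\in(0,1)$ that may decrease finitely many times, depend only on $n,\sigma,M$.

\emph{Step 1: the effective source.}
Let $\mathcal I=(-\Delta)^{-\sigma}$ be the Riesz potential, and set
\[
 f=\one_{\{|x|\geq1\}}Vu,\qquad v=u-\mathcal I(\one_{B_1}Vu).
\]
Then $(-\Delta)^\sigma v=f$. H\"older's inequality with a large exponent gives
\begin{equation}\label{eq:uv}
 \norm{u-v}_{L^\infty}\leq C\eps^\alpha.
\end{equation}
We apply Lemma~\ref{lem:mellin} to $v$ and $f$, and we use the functions $v_j,F,F_0,\Phi,\beta_\nu$ and the projections $\Pi_\nu$ defined there.

The function $v$ is bounded and holomorphic in the complex ball of radius $1/3$, and $\norm v_{L^2(B_1)}\leq C\eps^\alpha$.
Interpolation with the resulting Lipschitz bound gives $|v|\leq C\eps^\alpha$ on $B_{1/4}$.
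For $\theta\in S^{n-1}$, the two-constants theorem then gives $|v(\zeta\theta)|\leq C\eps^\alpha$ for complex $|\zeta|\leq1/5$.
By Cauchy's estimates,
\begin{equation}\label{eq:taylor}
 |v_j|\leq C\eps^\alpha5^j,\qquad j\geq0.
\end{equation}
The multiplier $\beta_\nu$ vanishes at the points $z_{\nu,k}=\nu+2\sigma+2k$, $k\geq0$.
These points have distance at least $\min\{2\sigma,2-2\sigma\}$ from the set $\nu+2\Z$, which contains the poles of $\Pi_\nu F_0$.
Thus \eqref{eq:mellin} and \eqref{eq:taylor} imply, for $\nu\geq2$,
\begin{equation}\label{eq:zeros}
 \norm{\Pi_\nu F(z_{\nu,k})}=\norm{\Pi_\nu F_0(z_{\nu,k})}\leq C\eps^\alpha10^{z_{\nu,k}}.
\end{equation}

\emph{Step 2: choice of the weight.}
For $t>0$, define
\[
 X(t)^2=\int_{|x|>1/10}|v|^2|x|^{-2t-n}\,dx,\qquad y(t)=-\frac{d}{dt}\log X(t).
\]
We have $X(1)\leq C$. The hypothesis on $B_R$ and \eqref{eq:uv} give
\begin{equation}\label{eq:lower}
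 X(t)\geq cR^{-t-n/2}.
\end{equation}
Since $\log X$ is convex, $y$ is nonincreasing. It is an average of $\log|x|$, so $y\geq-\log10$.
Moreover, $(t-1)y(t)\leq\log X(1)-\log X(t)$ for $t>1$. Hence $y(t)\leq\log R+1$ for $t\geq R$.

Let $N=\lceil C_0R\rceil$, where $C_0\geq1$ is chosen in Step 3.
Consider the intervals
\[
 [50Ni+\tfrac12,\ 50N(i+1)+\tfrac12],\qquad 1\leq i\leq\lceil100(\log R+4)\rceil.
\]
On at least one of them, $y$ varies by at most $1/100$.
Let $\tau$ be its midpoint and put $r_*=e^{y(\tau)}$.
Then $\tau\in\Z+\frac12$, $75N\leq\tau\leq CN\log R$ and $1/10\leq r_*\leq eR$. Also,
\begin{equation}\label{eq:flat}
 r_*^{t-\tau}X(t)\leq e^{|t-\tau|/100}X(\tau)\qquad\text{for }|t-\tau|\leq25N.
\end{equation}
By Plancherel's theorem,
\[
 X(\tau)^2=\frac1{2\pi}\sum_{\nu\geq0}\int_\R\norm{\Pi_\nu F(\tau+i\xi)}^2d\xi=X_1^2+X_2^2.
\]
Here $X_1^2$ is the contribution of the pairs $(\nu,\xi)$ with $|\tau+i\xi-\nu|\geq N$, and $X_2^2$ is the remainder.

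\emph{Step 3: the coercive part.}
Let $z=\tau+i\xi$ with $|z-\nu|\geq N$, and put $w=(\nu-z)/2$.
Stirling's formula gives $|\Gamma(w)/\Gamma(w+\sigma)|\leq C|w|^{-\sigma}$ if $\Re w>0$.
If $\Re w<0$, the same bound follows from
\[
 \frac{\Gamma(w)}{\Gamma(w+\sigma)}=\frac{\sin\pi(w+\sigma)}{\sin\pi w}\,\frac{\Gamma(1-w-\sigma)}{\Gamma(1-w)},
\]
because $\Re w\in\frac14+\frac12\Z$.
The other quotient in \eqref{eq:beta} is at most $C\tau^{-\sigma}$. Therefore $|\beta_\nu(z)|\leq CN^{-2\sigma}$.

On the line $\Re z=\tau$, the $L^2$ norm of $F_0$ is at most $C\eps^\alpha10^\tau$ by \eqref{eq:taylor}.
Since $|f|\leq M|u|$, Plancherel's theorem, \eqref{eq:uv} and \eqref{eq:flat} bound the $L^2$ norm of $\Phi$ on this line by
\[
 CX(\tau-2\sigma)+C\eps^\alpha\leq CR^{2\sigma}X(\tau)+C\eps^\alpha.
\]
It follows from \eqref{eq:mellin} that
\[
 X_1\leq C(R/N)^{2\sigma}X(\tau)+C\eps^\alpha10^\tau,
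\]
with $C$ independent of $C_0$. We fix $C_0$ so that the first term is at most $X(\tau)/4$.

\emph{Step 4: the part near the pole.}
Let $z=\tau+i\xi$ with $|z-\nu|<N$, and set $G(\zeta)=r_*^{\zeta-\tau}\Pi_\nu F(\zeta)$.
If $|\zeta-\nu|=20N$, then $t=\Re\zeta$ satisfies $|t-\tau|\leq21N$.
Split the integral defining $F$ at $r=r_*$, and apply the Cauchy--Schwarz inequality and \eqref{eq:flat}. This gives
\[
 \norm{G(\zeta)}\leq\sum_\pm r_*^{t\pm1-\tau}X(t\pm1)\leq2e^{N/4}X(\tau).
\]
We interpolate $G$ at the nodes $z_{\nu,k}$, $0\leq k<N$.
They are at distance at most $3N$ from $z$, at least $18N$ from the circle $|\zeta-\nu|=20N$, and at least $2$ from each other.
Hermite's remainder formula yields
\[
 \norm{G(z)}\leq\tfrac{20}{19}\,6^{-N}\max_{|\zeta-\nu|=20N}\norm{G(\zeta)}+N(3N)^N\max_{k<N}\norm{G(z_{\nu,k})}.
\]
Since $|z_{\nu,k}-\tau|\leq3N$, the estimate \eqref{eq:zeros} gives
\[
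 \norm{\Pi_\nu F(z)}=\norm{G(z)}\leq3\cdot6^{-N}e^{N/4}X(\tau)+\eps^\alpha e^{CR\log R}.
\]
At most $2N$ values of $\nu$ occur, each with $|\xi|<N$.
For large $R$ we obtain $X_2\leq X(\tau)/4+\eps^\alpha e^{CR\log R}$.

Steps 3 and 4 give $X(\tau)\leq\eps^\alpha e^{CR\log R}$.
On the other hand, \eqref{eq:lower} gives $X(\tau)\geq e^{-CR\log^2R}$. Comparing the two bounds proves the lemma.
\end{proof}

Nonlocality enters through \eqref{eq:zeros}.
For $\sigma=1$ the zeros of $\beta_\nu$ cancel against its poles, and the lemma is false by Meshkov's example \cite{Meshkov}.
The mass is removed by the standard device of adding a variable.

\begin{lemma}\label{lem:influence}
Let $\psi$ be a normalized eigenfunction of $H_D$ with eigenvalue $E\in[0,1]$.
Let $j\in\Z^d$ and $R\geq2$, and suppose that $\int_{j+B_R}|\psi|^2\geq1/2$. Then
\[
 \langle\psi,\varphi_j\psi\rangle\geq\exp(-CR\log^2R).
\]
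\end{lemma}

\begin{proof}
We have $(-\Delta+m^2)^\sigma\psi=V\psi$ with $|V|\leq C$, and $|\psi|\leq C$ by Lemma~\ref{lem:basic}(c).
The function $u(x,x')=\psi(j+\delta_0x)e^{im\delta_0x'}$ on $\R^d\times\R$ solves
\[
 (-\Delta)^\sigma u=\delta_0^{2\sigma}V(j+\delta_0x)\,u.
\]
It satisfies $\norm u_{L^2(B_{CR})}\geq c$ and $\norm u_{L^2(B_1)}^2\leq C\langle\psi,\varphi_j\psi\rangle$.
We conclude by Lemma~\ref{lem:uc} with $n=d+1$.
\end{proof}

Let $h$ be the least integer with $A:=(3/2)^h\geq20d+1$, and put $p=2Ad\geq42d$.
For large $L_0$ we have $L_k^{20d}\leq L_{k+h}\leq L_k^A$ for all $k$.
We also set
\[
 \kappa=\min\{\mu([0,1/3]),\ \mu([2/3,1])\}>0.
\]
The next proposition is a Wegner estimate of arbitrary polynomial order.

\begin{proposition}\label{prop:wegner}
For each $q\geq1$ there is a number $L_*(q)$, independent of $L_0$, with the following property.
Let $E\in[0,E_0]$, $\ell=L_k$ and $L=L_{k+h}\geq L_*(q)$.
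Suppose that an $\ell$-box is $E$-bad with probability at most $\ell^{-p}$, and that a site is $(k,E)$-free with probability at least $1/2$.
Then every $L$-box $\Lambda$ satisfies
\[
 \PP\bigl(\dist(E,\spec H_\Lambda)<2\epsilon_{k+h}\bigr)\leq L^{-q}.
\]
\end{proposition}

\begin{proof}
In this proof, ``bad box'' means an $E$-bad $\ell$-box. Put
\[
 K=\lceil q\rceil+1,\qquad J=\lceil10(q+d+1)\rceil,\qquad\theta=\frac1{5K(J+1)},\qquad\delta=e^{-2\ell^{3/4}}.
\]
The inequalities below hold for large $L$. They use only $L^{1/A}\leq\ell\leq L^{1/(20d)}$ and $c(\log L)^{-2d-4}\leq\gamma\leq1$, so the threshold does not depend on $L_0$.
By independence, $\Lambda$ contains $K+1$ disjoint bad boxes with probability at most
\begin{equation}\label{eq:many}
 \bigl((3L)^d\ell^{-p}\bigr)^{K+1}\leq(3^dL^{-d})^{K+1}\leq\tfrac12L^{-q}.
\end{equation}

We shall use the following consequence of Lemma~\ref{lem:max} twice.
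Suppose that the points not protected in a finite set $D$ lie in a union $U$ of at most $K$ boxes of the form $\Lambda_{4\ell}(x')$.
Then every normalized eigenfunction $\psi$ of $H_D$ with eigenvalue in $[E-\delta,E+\delta]$ satisfies
\begin{equation}\label{eq:localized}
 \norm{\chi_a\psi}\leq e^{-\gamma\dist(a,U)},\qquad\sum_{\dist(a,U)\leq\ell}\norm{\chi_a\psi}^2\geq\frac12.
\end{equation}
The second bound follows from the first. By Lemma~\ref{lem:basic}(c), there are at most $CK\ell^d$ such eigenvalues, counted with multiplicity.

\emph{Step 1: one resonance produces $J$ nested resonances.}
For $x\in\Lambda$ and $g\in\{0,\dots,K-1\}$, define
\[
 \rho_i=\lfloor L^{1/2+(g(J+1)+i)\theta}\rfloor,\qquad
 D_i=\Lambda\cap\Lambda_{\rho_i}(x),\qquad\eta_i=e^{-\gamma\rho_i/3},\qquad0\leq i\leq J.
\]
All these radii are at most $L^{7/10}$. Let $\mathcal E(x,g)$ be the event that both of the following hold.
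\begin{enumerate}
\item[(E1)] The set $D_J$ contains at most $K$ disjoint bad boxes, and every bad box in $D_J$ has its center in $\Lambda_{\rho_0}(x)$.
\item[(E2)] $\dist(E,\spec H_{D_i})\leq\eta_i$ for $1\leq i\leq J$.
\end{enumerate}
Suppose that $\Lambda$ contains at most $K$ disjoint bad boxes and that $H_\Lambda\psi=E'\psi$, with $\norm\psi=1$ and $|E'-E|<2\epsilon_{k+h}$.
We claim that one of the events $\mathcal E(x,g)$ occurs.

Take a maximal disjoint family of bad boxes in $\Lambda$, and let $U$ be the union of the $4\ell$-boxes with the same centers.
By Lemma~\ref{lem:cover}, $U$ contains all unprotected points, so \eqref{eq:localized} holds.
Choose one of these centers $x$ such that the cubes of $\Lambda_{5\ell}(x)$ carry at least $1/(2K)$ of the mass of $\psi$.
The $K$ intervals $(\rho_0/2,4\rho_J]$ obtained for the different values of $g$ are disjoint.
Choose $g$ so that no center has its distance from $x$ in this interval. Then (E1) holds.

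To prove (E2), fix $i\geq1$ and put $\phi=R_\emptyset(E')W_{D_i}\psi$.
Since $\psi=R_\emptyset(E')W_\Lambda\psi$, we have
\[
 \psi-\phi=R_\emptyset(E')W_{\Lambda\setminus D_i}\psi,\qquad(H_{D_i}-E')\phi=W_{D_i}(\psi-\phi).
\]
Let $|a-x|\leq\rho_i+s_0$, and let $b$ satisfy $\chi_bW_{\Lambda\setminus D_i}\neq0$, so that $|b-x|\geq\rho_i-s_0$.
If $|b-x|\leq2\rho_i$, then $\dist(b,U)\geq\rho_i/2$. Otherwise $|a-b|\geq\rho_i/2$.
Lemma~\ref{lem:basic}(b) with $\lambda=E_1$ and \eqref{eq:localized} therefore give
\[
 \norm{\chi_a(\psi-\phi)}\leq CL^de^{-\gamma\rho_i/2}.
\]
Hence $\norm\phi^2\geq1/(4K)$ and $\norm{(H_{D_i}-E')\phi}\leq CL^{2d}e^{-\gamma\rho_i/2}$.
Since $2\epsilon_{k+h}\leq\eta_i/2$, this proves (E2) and the claim.

\emph{Step 2: choice of the variables.}
Fix $x$ and $g$. Write $\mu=\kappa\mu_0+\kappa\mu_1+(1-2\kappa)\mu_2$, where $\mu_0$ and $\mu_1$ are the normalized restrictions of $\mu$ to $[0,1/3]$ and $[2/3,1]$.
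We may then realize each $\omega_j$ by letting an independent fair coin select one of two random numbers $\omega_j^-\leq\omega_j^+$.
With probability $2\kappa$ these are drawn from $\mu_0$ and $\mu_1$; otherwise they are equal and drawn from $\mu_2$.

Choose $e\in\{-1,1\}^d$ such that $x+te\in\Lambda$ for all integers $0\leq t\leq L$. Define the sets of \emph{candidates}
\[
 \mathcal C_i=\{x+te:\ t\in10\ell\Z,\ 2\rho_{i-1}\leq t\leq3\rho_{i-1}\},\qquad1\leq i\leq J.
\]
The sets $\mathcal C_1,\dots,\mathcal C_i$ lie in $D_i$, at distance at least $10\ell$ from its complement. The remaining candidates lie outside $D_i$.

Let $S_i$ consist of the sites $j\in\mathcal C_i$ that are $(k,E)$-free and satisfy $\omega_j^+-\omega_j^-\geq1/3$. Put $S=S_1\cup\dots\cup S_J$.
Whether a candidate $j$ is free depends only on the couplings in $\Lambda_\ell(j)\setminus\{j\}$, and this set contains no candidate.
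Thus the events $\{j\in S\}$ are independent, have probability at least $\kappa$, and are independent of the coins at the candidates.
Since $|\mathcal C_i|\geq cL^{9/20}$, Hoeffding's inequality shows that
\begin{equation}\label{eq:enough}
 |S_i|\geq L^{2/5}\qquad\text{for }1\leq i\leq J,
\end{equation}
except with probability $J\exp(-L^{1/4})$.

We now condition on all variables other than the coins at the sites of $S$. These coins remain independent and fair.
Let $\mathcal B$ be the event that (E1) holds when only the boxes disjoint from $S$ are counted.
This event is determined by the conditioning, and it is implied by (E1).
We assume from now on that $\mathcal B$ and \eqref{eq:enough} hold.

Every $\ell$-box centered in $S$ is $E$-good for all values in $[0,1]$ of the couplings in $S$.
By Lemma~\ref{lem:cover}, there is a set $U$, which is a union of at most $K$ boxes $\Lambda_{4\ell}(x')$ with $|x'-x|\leq\rho_0$, that contains the unprotected points of every $D_i$, $i\geq1$, for all these values.

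\emph{Step 3: the Sperner argument.}
Fix $i\geq1$ and the coins in $S_1,\dots,S_{i-1}$.
Regard $H_{D_i}$ as a function of the couplings $t\in[0,1]^{S_i}$, and let $\lambda_1(t)\leq\lambda_2(t)\leq\cdots$ be its min-max values.
Let $\psi$ be a normalized eigenfunction with eigenvalue in the window $[E-\delta,E+\delta]$.
By \eqref{eq:localized} and Lemma~\ref{lem:influence},
\begin{equation}\label{eq:two-sided}
 \exp(-C\rho_{i-1}\log^2L)\leq\langle\psi,\varphi_j\psi\rangle\leq Ce^{-\gamma\rho_0},\qquad j\in S_i.
\end{equation}

Along a segment in $[0,1]^{S_i}$, each $\lambda_n$ is Lipschitz continuous.
While it stays in the window, it is piecewise analytic, and its derivative is $\sum_j\dot t_j\langle\psi,\varphi_j\psi\rangle$ for a normalized eigenfunction $\psi$ \cite[Chapter VII]{Kato}.
We have $CLe^{-\gamma\rho_0}+\eta_i<\delta$.
Hence the upper bound in \eqref{eq:two-sided} shows the following: if $|\lambda_n(t)-E|\leq\eta_i$ for one $t$, then $\lambda_n$ lies in the window for all $t$.
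Counting at $t=0$, we see that at most $CK\ell^d$ indices $n$ have this property.

Fix such an index. Changing one coin in $S_i$ from $\omega_j^-$ to $\omega_j^+$ raises $\lambda_n$ by at least
\[
 \tfrac13\exp(-C\rho_{i-1}\log^2L)>2\eta_i.
\]
Here we used the lower bound in \eqref{eq:two-sided} and $\gamma\rho_i\geq cL^\theta(\log L)^{-2d-4}\rho_{i-1}$.
The outcomes of the coins for which $|\lambda_n-E|\leq\eta_i$ therefore form an antichain in $\{-,+\}^{S_i}$.
By Sperner's theorem, an antichain in $\{-,+\}^s$ has at most $\binom{s}{\lfloor s/2\rfloor}\leq2^ss^{-1/2}$ elements.
Thus the $i$th condition in (E2) has conditional probability at most
\[
 CK\ell^dL^{-1/5}\leq L^{-1/10}.
\]

This condition does not involve the coins in $S_{i+1},\dots,S_J$.
Revealing the coins in $S_1,\dots,S_J$ in this order, we obtain
\[
 \PP(\mathcal E(x,g))\leq L^{-J/10}+J\exp(-L^{1/4}).
\]
The sum over the at most $K(3L)^d$ pairs $(x,g)$ is bounded by $\frac12L^{-q}$.
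Together with \eqref{eq:many}, this completes the proof.
\end{proof}

We can now run the induction on scales. Define
\[
 p_k=\sup_{E\in[0,E_0]}\PP(\Lambda_{L_k}(0)\text{ is $E$-bad}),\qquad
 v_k=\sup_{\Lambda,\Lambda'}\PP(\Lambda,\Lambda'\text{ are both $E$-bad for some }E\in[0,E_0/2]),
\]
where the second supremum is over pairs of disjoint $L_k$-boxes.

\begin{proposition}\label{prop:msa}
If $L_0$ is large enough, then $p_k+v_k=O(L_k^{-q})$ for every $q>0$.
\end{proposition}

\begin{proof}
Let $k\leq h$ and $\Lambda=\Lambda_{L_k}(j)$.
Except with probability $(3L_k)^d(1-\kappa)^{n_0}\leq L_k^{-p}$, the hypothesis of Lemma~\ref{lem:basic}(a) holds for $D=\Lambda$ and $n=n_0$ without using the site $j$.
In that case $H_\Lambda\geq2E_0$ for every value of $\omega_j$.
By Lemma~\ref{lem:basic}(b), the site $j$ is then $(k,E)$-free for all $E\in[0,E_0]$.
In particular, $p_k,v_k\leq L_k^{-p}$ for $k\leq h$.

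For $k>h$, call an $L_k$-box $\Lambda$ \emph{$E$-tame} if $\dist(E,\spec H_\Lambda)\geq2\epsilon_k$ and $\Lambda$ does not contain two disjoint $E$-bad $L_{k-1}$-boxes.
By Lemma~\ref{lem:step}(a), an $E$-tame box is $E'$-good whenever $|E'-E|\leq\epsilon_k$.
Let $t_k$ be the supremum over $E\in[0,E_0]$ of the probability that an $L_k$-box is not $E$-tame.

Suppose that $p_i\leq L_i^{-p}$ for all $i<k$.
By Lemma~\ref{lem:step}(b), a site fails to be $(k-h,E)$-free with probability at most
\[
 L_0^{-p}+\sum_{i\geq0}(3L_{i+1})^dL_i^{-p}\leq\frac12.
\]
Proposition~\ref{prop:wegner} therefore applies and gives
\begin{equation}\label{eq:recursion}
 p_k\leq t_k\leq(3L_k)^{2d}p_{k-1}^2+L_k^{-q}\qquad\text{if }L_k\geq L_*(q).
\end{equation}
Take $L_0\geq L_*(p+1)$. Since $L_{k-1}^{-2p}\leq L_k^{-4p/3}$, it follows by induction that $p_k\leq t_k\leq L_k^{-p}$ for all $k>h$.

Now \eqref{eq:recursion} holds for every $q$ once $k$ is large.
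The number $p'=\liminf_k\log(1/p_k)/\log L_k$ thus satisfies $p'\geq p$ and $p'\geq\frac43p'-2d$.
Since $p>6d$, this forces $p'=\infty$. Hence $p_k$ and $t_k$ decay faster than any power of $L_k$.

Next, let $k>h$, and suppose that the disjoint $L_k$-boxes $\Lambda,\Lambda'$ are both $E$-bad for some $E\in[0,E_0/2]$.
If $H_\Lambda$ has an eigenvalue $E'$ with $|E'-E|<\epsilon_k$, then $E'\in[0,E_0]$ and $\Lambda'$ is not $E'$-tame.
By independence and Lemma~\ref{lem:basic}(d), this has probability at most $CL_k^dt_k$. The same holds with the two boxes exchanged.
In the remaining case, Lemma~\ref{lem:step}(a) shows that each of the two boxes contains two disjoint $E$-bad $L_{k-1}$-boxes. Therefore
\[
 v_k\leq(3L_k)^{4d}v_{k-1}^2+CL_k^dt_k.
\]
Since $p>24d$, induction gives $v_k\leq L_k^{-p/2}$.
The number $p''=\liminf_k\log(1/v_k)/\log L_k$ then satisfies $p''>12d$ and $p''\geq\frac43p''-4d$, so $p''=\infty$.
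\end{proof}

From now on $L_0$ is fixed, $E_*=E_0/2$, and constants may depend on $L_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $H_D\psi=E\psi$ and that $Q=\Lambda_{L_k}(a)\subset D$ is $E$-good.
Then $\psi=R_Q(E)W_{D\setminus Q}\psi$, and so
\begin{equation}\label{eq:poisson}
 \norm{\chi_a\psi}\leq Ce^{L_k^{3/4}}\sum_{|c-a|\geq L_k/2}e^{-\gamma|c-a|}\norm{\chi_c\psi}.
\end{equation}

To prove (ii), we may assume that $2L_k<|a-b|\leq2L_{k+1}$ for some $k$.
Except with probability $v_k$, for every $E\in I$ one of the boxes $\Lambda_{L_k}(a)$ and $\Lambda_{L_k}(b)$ is $E$-good.
Let $D$ be a box containing both, and let $\{\psi_n\}$ be an orthonormal basis of eigenfunctions for the spectrum of $H_D$ in $I$.
Each $\psi_n$ satisfies \eqref{eq:poisson} at $a$ or at $b$.
By Lemma~\ref{lem:basic}(c), $\sum_n\norm{\chi_c\psi_n}^2\leq C$ for every $c$. The Cauchy--Schwarz inequality then gives
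\[
 \sum_n\norm{\chi_a\psi_n}\norm{\chi_b\psi_n}\leq Ce^{-\gamma L_k/4}.
\]
As $D$ exhausts $\Z^d$, the operators $H_D$ converge to $H$ in the strong resolvent sense. Hence
\[
 \norm{\chi_ag(H)\chi_b}\leq Ce^{-\gamma L_k/4}
\]
for all continuous $g$ with $|g|\leq1$ and compact support in $(-\infty,E_*)$.
Such functions compute the total variation of a complex spectral measure on this open interval, so the bound extends to all Borel functions with $|g|\leq\one_I$.
The left-hand side of \eqref{eq:dynamical} is therefore at most $Ce^{-\gamma L_k/4}+v_k$, and (ii) follows from Proposition~\ref{prop:msa}.

By (ii), almost surely $\sum_a\sup_g\norm{\chi_ag(H)\chi_b}<\infty$ for every $b$.
Thus, for all $b$ and all $f\in L^2(\R^d)$,
\[
 \lim_{R\to\infty}\sup_{t\in\R}\norm{\one_{\{|x|>R\}}e^{-itH}\one_I(H)\chi_bf}=0.
\]
The operators $\chi_a(H+1)^{-1}$ are compact. By the RAGE theorem \cite[Section 5.2]{Teschl}, the spectrum in $I$ is pure point.

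It remains to prove the decay of eigenfunctions.
By the Borel--Cantelli lemma, almost surely the following holds for all large $k$: for no $E\in I$ does $\Lambda_{20L_{k+1}}(0)$ contain two disjoint $E$-bad $L_k$-boxes.
Let $H\psi=E\psi$ with $E\in I$ and $\norm\psi=1$, and choose $a_0$ with $\chi_{a_0}\psi\neq0$.
By \eqref{eq:poisson}, the box $\Lambda_{L_k}(a_0)$ is $E$-bad for all large $k$.
For such $k$, every point $b$ with $2L_k<|b-a_0|\leq10L_{k+1}$ is the center of an $E$-good box, and hence is protected in $\Z^d$.
If $4L_k\leq|a-a_0|<4L_{k+1}$, Lemma~\ref{lem:max} gives $\norm{\chi_a\psi}\leq e^{-\gamma|a-a_0|/2}$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dos}]
By Lemma~\ref{lem:basic}(c), it suffices to consider small $\eps$.
Let $k$ be the largest integer with $\eps\leq\exp(-2L_k^{3/4})$, so that $|\log\eps|\leq2L_k^{9/8}$.
Put $P=\one_{[E-\eps,E+\eps]}(H)$ and $Q=\Lambda_{L_k}(0)$. If $Q$ is $E$-good, then
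\[
 P=R_Q(E)\bigl(W_{\Z^d\setminus Q}+H-E\bigr)P.
\]
By \eqref{eq:good} and Lemma~\ref{lem:basic}(c), this implies $\norm{\chi_0P}_{\rm HS}\leq C\exp(-L_k^{3/4})$.
If $Q$ is $E$-bad, we still have $\norm{\chi_0P}_{\rm HS}\leq C$. Therefore
\[
 \mathcal N([E-\eps,E+\eps])\leq C\exp(-2L_k^{3/4})+Cp_k,
\]
and Proposition~\ref{prop:msa} completes the proof.
\end{proof}

\section{Conclusion}

Relativistic fractional Schr\"odinger operators with an alloy-type potential are localized at the bottom of the spectrum, in every dimension and for every order $0<\sigma<1$.
No regularity of the single-site law and no covering condition is needed.
Nonlocality helps the proof: it yields an almost exponential lower bound for eigenfunctions, and this bound leads to probability estimates of every polynomial order.

We have not treated the massless case.
Lemma~\ref{lem:uc} applies there, but the resolvent kernel decays only like a power, so Lemma~\ref{lem:basic}(b) fails.
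Energies away from the bottom of the spectrum are also outside the scope of our argument.

\appendix
\section{Useful lemmas}

Let $n\geq2$, and let $\Pi_\nu$ be the projection of $L^2(S^{n-1})$ onto the spherical harmonics of degree $\nu$. Put
\begin{equation}\label{eq:beta}
 \beta_\nu(z)=2^{-2\sigma}\,
 \frac{\Gamma\bigl(\frac{\nu-z}2\bigr)}{\Gamma\bigl(\frac{\nu-z+2\sigma}2\bigr)}\,
 \frac{\Gamma\bigl(\frac{\nu+z+n-2\sigma}2\bigr)}{\Gamma\bigl(\frac{\nu+z+n}2\bigr)}.
\end{equation}
The Riesz potential $\mathcal I$ is convolution with $\mathcal K(x)=c_{n,\sigma}|x|^{2\sigma-n}$.
For a spherical harmonic $Y$ of degree $\nu$, the formula for the Fourier transform of $|x|^{-a}Y(x/|x|)$ in \cite[Chapter IV, Theorem 4.1]{SW} gives
\begin{equation}\label{eq:bochner}
 \mathcal I\bigl(|x|^{-z-n}Y\bigr)=\beta_\nu(z)\,|x|^{2\sigma-z-n}Y,\qquad2\sigma-n<\Re z<0.
\end{equation}

\begin{lemma}\label{lem:mellin}
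Suppose that $(-\Delta)^\sigma v=f$ in $\R^n$, that $|v|,|f|\leq M$, and that $f=0$ in $B_1$.
Then $v$ extends holomorphically from $B_{1/3}$ to $\{\zeta\in\C^n:|\zeta|<1/3\}$, with $|v|\leq CM$.
Write its Taylor series as $v(r\theta)=\sum_{j\geq0}r^jv_j(\theta)$. For $\Re z>2$, define the $L^2(S^{n-1})$-valued functions
\[
 F(z)=\int_{1/10}^\infty v(r\,\cdot)\,r^{-z}\frac{dr}r,\qquad
 F_0(z)=\sum_{j\geq0}\frac{10^{z-j}}{j-z}\,v_j,\qquad
 \Phi(z)=\int_1^\infty f(r\,\cdot)\,r^{2\sigma-z}\frac{dr}r.
\]
Then $\Pi_\nu v_j=0$ unless $j\in\{\nu,\nu+2,\dots\}$, and, as meromorphic functions,
\begin{equation}\label{eq:mellin}
 \Pi_\nu F(z)+\Pi_\nu F_0(z)=\beta_\nu(z)\,\Pi_\nu\Phi(z),\qquad\Re z>2.
\end{equation}
\end{lemma}

\begin{proof}
The statement on $\Pi_\nu v_j$ holds for every homogeneous polynomial of degree $j$.
We also note that $F+F_0=0$ when $v$ is replaced by a polynomial of degree at most two.

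Let $f_k=\one_{B_k}f$. For $2\sigma-n<\Re z<0$, the sum $F+F_0$ formed with $\mathcal If_k$ equals the full integral $\int_0^\infty(\mathcal If_k)(r\,\cdot)\,r^{-z-1}dr$.
Fubini's theorem and \eqref{eq:bochner} give the identity in \eqref{eq:mellin} for the pair $(\mathcal If_k,f_k)$ in this strip.
By analytic continuation, it holds for $\Re z>2$.
It therefore also holds for $(w_k,f_k)$, where
\[
 w_k(x)=\int\bigl(\mathcal K(x-y)-\mathcal K(-y)-x\cdot\nabla\mathcal K(-y)\bigr)f_k(y)\,dy.
\]
For $|y|\geq2|x|$, the kernel is $O(|x|^2|y|^{2\sigma-n-2})$.
Estimating its three terms separately on $1\leq|y|\leq2|x|$, we obtain $|w_k(x)|\leq CM|x|^2$ on $\R^n$.
For complex $|\zeta|\leq1/3$ and $|y|\geq1$, we have $|(\zeta-y)\cdot(\zeta-y)-|y|^2|\leq\frac79|y|^2$.
Hence the kernel is holomorphic in this complex ball and is $O(|y|^{2\sigma-n-2})$ there.

Thus $w_k$ converges to a function $w$, pointwise on $\R^n$ and uniformly on the complex ball.
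By dominated convergence, \eqref{eq:mellin} holds for $(w,f)$.
If $\phi$ is a Schwartz function whose Fourier transform vanishes near zero, then
\[
 \int w\phi=\lim_{k\to\infty}\int f_k\,\mathcal I\phi=\int f\,\mathcal I\phi=\int v\phi.
\]
So $v-w$ is a polynomial. Since $|v-w|\leq CM(1+|x|^2)$, its degree is at most two and its coefficients are $O(M)$.
Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\ell\geq4$, and let $D\subset\Z^d$ be a product of intervals, each with at least $2\ell+1$ points.
Let the points of $S\subset D$ have distance at least $10\ell$ from each other and from $\Z^d\setminus D$.
If $\dist(a,D)<\ell/4$, then there is an $\ell$-box $Q\subset D$, centered within distance $2\ell$ of $a$, such that $\dist(a,D\setminus Q)\geq\ell/4$ and $Q$ is either centered at a point of $S$ or disjoint from $S$.

Consequently, if $\ell=L_k$ and the $\ell$-boxes centered in $S$ are $E$-good, then every point that is not protected in $D$ lies within distance $2\ell$ of the center of an $E$-bad $\ell$-box contained in $D\setminus S$.
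\end{lemma}

\begin{proof}
If $|a-j|\leq\ell/2$ for some $j\in S$, take $Q=\Lambda_\ell(j)$.

If $\ell/2<|a-j|\leq3\ell$ for some $j\in S$, choose a coordinate with $|a_i-j_i|>\ell/2$.
Let $Q$ be the box $\Lambda_\ell(a)$ shifted by $\lceil\ell/2\rceil$ in this coordinate, away from $j$.
Then $Q\subset\Lambda_{5\ell}(j)\setminus\{j\}$ and $\dist(a,\Z^d\setminus Q)\geq\ell/2$.

If $\dist(a,S)>3\ell$, let $Q\subset D$ be the $\ell$-box whose center is closest to $a$ in each coordinate.
Its center is within distance $5\ell/4$ of $a$, so $Q\cap S=\emptyset$. Moreover, $\dist(a,D\setminus Q)>\ell$.

Finally, every point with $\dist(a,D)\geq\ell/4$ is protected by the empty set. This gives the last assertion.
\end{proof}

\end{document}
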